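# The honeycomb problem on curved surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed oriented surface of area 1 that is not flat, the shortest partition into $N$ cells of equal area exceeds the honeycomb length $\sqrt[4]{12}\sqrt N$ by an amount that stays between two positive constants. It has at least $c\sqrt N$ defects in every curved open set. The same method shows that the polyhedron with $N$ faces of least area for its volume has on the order of $\sqrt N$ faces that are not hexagons.

## 1. Introduction

The skeletons of certain radiolaria look like honeycombs wrapped around a sphere. D'Arcy Thompson pointed out that their cells cannot all be hexagons [Th]. Euler's formula, however, asks for very little. Twelve pentagons satisfy it, no matter how many cells there are, and it is natural to guess that an economical design has no other irregularity.

Goldberg made this guess for the isoperimetric problem for polyhedra. He conjectured that the best polyhedron with $N\ge14$ faces has twelve pentagons and $N-12$ hexagons [G]. L. Fejes Tóth proved a lower bound that is asymptotically attained by hexagonal faces [FT], and Gruber showed that all but $o(N)$ faces of the best polyhedron are nearly regular hexagons [Gr01].

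The honeycomb problem has a parallel history. Hales proved that regular hexagons give the shortest partition of the plane into equal areas [H01], and that the dodecahedron gives the shortest partition of the sphere into twelve equal areas [H02]. Maurmann, Engelstein, Marcuccio and Pritchard showed that the planar honeycomb determines the leading term on every compact surface, with an error $o(\sqrt N)$ [MEMP]. The best partitions of the sphere found numerically by Cox and Flikkema again have twelve pentagons and $N-12$ hexagons, throughout the range $N\ge14$ that they examined [CF]. In the flat case, quantitative forms of Hales's theorem are due to Caroccia and Maggi [CM] and to Caroccia, DeMason and Maggi [CDM], who bound the number of defects from above.

Physicists have reason to doubt the guess. Calculations for particles on a sphere [PDM], [BNT] and experiments on colloids [B+] show chains of extra defects, called scars, whose number of defects grows with the radius. We know of no proof of this behavior for the exact minimizers of a classical geometric problem.

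This paper gives such a proof, for the honeycomb problem on every curved closed oriented surface and for the isoperimetric problem for polyhedra. In both problems it finds the exact order of the error in the hexagonal approximation. In particular, Goldberg's conjecture fails for every large $N$. The defects of an optimal honeycomb cannot even be confined to twelve scars, for they appear in every open subset of the sphere.

The results determine orders of magnitude only. We do not prove that the second term has a limit, and we do not address the three-dimensional Kelvin problem.

The proof has three parts.

- Hales's hexagonal isoperimetric inequality shows that the excess length controls the distortion of the hexagons.
- The key inequality, Theorem 4, says that on a curved surface the distortion and the number of defects cannot both be small. Its proof uses the rigidity theorem of Friesecke, James and Müller [FJM].
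- A construction makes the excess bounded. It cuts the surface into small crystals along a dyadic hierarchy of seams. The seams of level $k$ have total length of order $2^k$ and join crystals whose directions differ by $O(4^{-k})$. A seam of angle $\theta$ costs $O(\theta\log(1/\theta))$ per unit length, so the total converges.

The estimate for one seam is an area-preserving form of the construction of Read and Shockley [RS]. See [LL] for its theory in flat elasticity.

## 2. Statement of the Theorems

Let $S$ be a smooth, closed, connected, oriented Riemannian surface of area 1. Divide it into $N$ *cells* of area $1/N$. The cells are sets of finite perimeter and need not be connected. The length of the partition is half the sum of their perimeters. Let $L_N$ be the least length, and set $h=\sqrt[4]{12}$. A regular hexagon of area 1 has perimeter $2h$.

**Theorem 1 (length).** *If $S$ is not flat, there are constants $c,C>0$ such that, for all large $N$,*
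$$h\sqrt N+c\ \le\ L_N\ \le\ h\sqrt N+C .$$
*If $S$ is flat, then $L_N-h\sqrt N\to0$.*

A *network* is a finite embedded graph with piecewise smooth edges and vertices of degree 3. Closed curves without vertices are allowed as edges. The components of the complement are its *regions*, and we require that each edge separate two different regions. A *hexagon* is a region that is a disk with six vertices.

A shortest partition exists, and the interfaces of every shortest partition form a network [M]. A cell is *hexagonal* if it consists of a single hexagon. A *defect* is an edge that borders a cell that is not hexagonal.

**Theorem 2 (defects).** *For large $N$, every shortest partition has the following properties.*

(a) *If $U\subset S$ is an open set on which the curvature is not identically zero, then $U$ contains at least $c_U\sqrt N$ defects. Here $c_U>0$ and the threshold for $N$ depend on $U$.*

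(b) *For each $\varepsilon>0$, all but $C_\varepsilon\sqrt N$ cells differ from a regular hexagon, drawn in normal coordinates, by a set of area at most $\varepsilon/N$.*

(c) *If the cells are connected, there are at most $C\sqrt N$ defects.*

Let $I_N$ be the least value of $\text{area}^3/\text{volume}^2$ among convex polyhedra with at most $N$ faces.

**Theorem 3 (polyhedra).** *There are constants $c,C>0$ such that, for all large $N$,*
$$cN^{-3/2}\ \le\ I_N-36\pi-\frac{20\sqrt3\,\pi^2}{N}\ \le\ CN^{-3/2}.$$
*Every minimizing polyhedron has between $c\sqrt N$ and $C\sqrt N$ faces that are not hexagons.*

From now on we multiply lengths by $\lambda=\sqrt N$ and call the resulting surface $S_\lambda$. The cells then have area 1. In normal coordinates on a ball of bounded radius, the metric is Euclidean up to $O(\lambda^{-2})$. The letters $c,C$ denote positive constants independent of $\lambda$, and $\lambda$ is always large.

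The *excess* of a network $\Gamma$ on $S_\lambda$ is
$$\operatorname{ex}(\Gamma)=\operatorname{length}(\Gamma)-h\sum_R\min(1,\operatorname{area}R),$$
where $R$ runs over the regions. For a shortest partition it equals $\lambda(L_N-h\sqrt N)$.

**Proposition 2.1.** *There is a partition of $S_\lambda$ into cells of area 1 with length at most $hN+C\lambda$. If $S$ is flat, there is one with length at most $hN+C\lambda^{1/2}\log\lambda$.*

This gives the upper bounds in Theorem 1. We postpone its proof to Section 6.

## 3. Honeycombs of small excess

Consider a positively oriented simple closed plane curve of length $L$, enclosing area $a$, and divided into edges by $n\ge2$ vertices. Let $x_e$ be the signed area between the edge $e$ and its chord, positive when the edge bulges outward. We also allow $n=0$, with a single edge and $x_e=a$. Let $\tau(x)$ be the point of $[-\frac12,\frac12]$ nearest to $x$, let $\gamma=0.0505$, and set
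$$\Delta=L+h\sum_e\tau(x_e)+\gamma(n-6)-2h\min(1,a).$$

Hales's inequality [H01, Theorem 4] states that $\Delta\ge0$ if $n\ge2$ and $a\ge\min(1,2\pi\sqrt3/(3n^2))$, with equality only for the regular hexagon of area 1. It also holds for curves that cross themselves, with signed areas.

Dido's inequality $|x_e|\le\operatorname{length}(e)^2/2\pi$ gives
$$|\tau(x_e)|\le\frac{\operatorname{length}(e)}{2\sqrt\pi},\qquad\text{hence}\qquad h|\tau(x_e)|\le0.53\operatorname{length}(e).\tag{3.1}$$

When $n=6$, let $\delta$ be the least number such that the vertices, in counterclockwise order, lie within $\delta$ of those of a regular hexagon of area 1. Let $\sigma$ be $L$ minus the total length of the chords. Call the curve *nearly regular* if $n=6$ and $\delta+\sigma\le10^{-3}$. For a hexagon of bounded perimeter on $S_\lambda$, we use these terms in normal coordinates at one of its vertices.

**Lemma 3.1.** *Suppose that $a\ge1/100$ or $n\ge7$. If the curve is nearly regular, then $\Delta\ge c(\delta^2+\sigma)$. Otherwise $\Delta\ge c(1+n+L)$.*

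Estimates of this kind appear in [CM] and [CDM]. We prove this form in the Appendix.

Let $\Gamma$ be the network of a shortest partition. Following [H01, Remark 2.7], we remove its small regions. If a region has area less than $1/50$ and at most six edges, we *burst* it: we merge it into the neighbor across its longest edge, delete all their common edges, and suppress vertices of degree 2. The result is again a network. We repeat until no such region is left, and call the final network $\Gamma'$.

Set $X=1+\max(0,\operatorname{ex}\Gamma)$. By Proposition 2.1, $X\le C\lambda$.

**Proposition 3.2.** *We have $\operatorname{ex}\Gamma\ge-C$. The areas of the burst regions add up to at most $CX$. If $n_R$ and $L_R$ denote the number of vertices and the perimeter of a region $R$ of $\Gamma'$, then*
$$\sum_{R\text{ nearly regular}}(\delta_R^2+\sigma_R)+\sum_{\text{other }R}(1+n_R+L_R)\le CX .$$

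*Proof.* A region of area $a<1/50$ has perimeter at least $3.5\sqrt a\ge24a$. Bursting it therefore lowers the excess by at least $4a-ha\ge2a$.

For a directed edge of $\Gamma'$ of length at most 20, define $x_e$ with the geodesic chord. For a closed edge, use the signed area of the small disk it bounds. For longer edges set $x_e=0$. The second inequality in (3.1) remains valid. Put
$$\Delta(R)=L_R+h\sum_{e\subset\partial R}\tau(x_e)+\gamma\,(n_R-6\chi(R))-2h\min(1,\operatorname{area}R).$$
When we sum over $R$, the terms in $\tau$ cancel, and Euler's formula gives
$$\sum_R\Delta(R)=2\operatorname{ex}\Gamma'-6\gamma\chi(S).\tag{3.2}$$

If $L_R>20$, then (3.1) gives $\Delta(R)\ge c(1+n_R+L_R)$.

If $L_R\le20$, each boundary curve bounds a small disk. Either $R$ lies inside one of these disks, or it is the complement of all of them. Assume for now that the second possibility does not occur. We compute in normal coordinates, with an error $O(\lambda^{-2})$.

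If $R$ is a disk, Lemma 3.1 applies, because $R$ was not burst.

If $R$ has holes, the boundary of a hole, with length $L_j$ and $n_j$ vertices, adds at least $0.47L_j+\gamma n_j+6\gamma$ to $\Delta(R)$. So $\Delta(R)\ge c(1+n_R+L_R)$ whenever Lemma 3.1 applies to the outer boundary. When it does not apply, $R$ has area less than $1/50$ and hence more than six edges. Then $n_R-6\chi(R)\ge\max(1,n_R)$, and
$$\Delta(R)\ge0.3L_R+\gamma\max(1,n_R).$$

The coordinate errors are absorbed, except on the nearly regular hexagons. There are at most $2N$ of these, so their errors add up to $O(1)$. By (3.2), the sum in the proposition is at most $C(\operatorname{ex}\Gamma'+C)$. In particular, $\operatorname{ex}\Gamma'\ge-C$.

If some region is the complement of small disks, then $\sum\min(1,\operatorname{area}R)\le C$, and again $\operatorname{ex}\Gamma'\ge-C$. In either case $\operatorname{ex}\Gamma\ge-C$, and the burst areas add up to at most $CX\le C\lambda$. Every region of $\Gamma'$ therefore has area at most $1+C\lambda$. This rules out the second possibility and completes the proof. ∎

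*Proof of Theorem 2(b) and (c).* The network $\Gamma'$ has at least $N-C\lambda$ regions. Given $\varepsilon'>0$, all but $C_{\varepsilon'}\lambda$ of them are nearly regular, satisfy $\delta^2+\sigma\le\varepsilon'$, and have absorbed area at most $\varepsilon'$. Apart from the absorbed area, each such region lies in a single cell. This proves (b).

If the cells are connected, then $\Gamma'=\Gamma$, and every closed edge has length at least 3. Proposition 3.2 then gives (c). ∎

The bound $\operatorname{ex}\Gamma\ge-C$ and Proposition 2.1 also prove the flat case of Theorem 1.

## 4. A curvature inequality for networks of hexagons

**Theorem 4 (curvature inequality).** *Let $U\subset S$ be an open set on which the curvature is not identically zero, and let $\Lambda\ge1$. There is $c>0$ such that the following holds for large $\lambda$.*

*Let $\mathcal H$ be a set of hexagonal regions of a finite graph on $S_\lambda$. Assume that each has perimeter at most $\Lambda$, area at least $1/\Lambda$, and vertices of degree 3. Suppose that the part of $U$ not covered by their closures lies in $D\ge1$ balls of radius 1. Set $E=\sum_{R\in\mathcal H}\delta_R^2$. Then*
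$$D\,(D+E)\ge c\lambda^2 .$$

The proof occupies Section 5.

**Lemma 4.1.** *Theorem 4 implies the lower bound in Theorem 1.*

*Proof.* Take $U=S$, and let $\mathcal H$ be the set of nearly regular hexagons of $\Gamma'$.

A connected region of area $a$ and perimeter $L$ can be covered by $C(1+a+L)$ unit balls. Indeed, if its diameter exceeds 2, every ball of radius $1/2$ centered in it contains a definite amount of its area or of its boundary.

By Proposition 3.2, we can therefore take $D\le CX$ and $E\le CX$. Theorem 4 gives $X\ge c\lambda$, and so $L_N-h\sqrt N\ge c$. ∎

**Lemma 4.2.** *Every edge of a shortest partition of $S_\lambda$ has length at most $C$.*

*Proof.* Merge the two cells that meet along the edge. By minimality, it is enough to divide their union into two sets of area 1 by a cut of bounded length.

Fix $k$ so that every ball of radius $2r$, for any $r$, is covered by $k$ balls of radius $r$. Let $A$ be a set of area at least $a$, where $0<a\le1$. Take the least $r$ for which some ball $B(x,r)$ meets $A$ in area $a/k$. Then $r\ge c\sqrt a$, and $B(x,2r)$ meets $A$ in area at most $a$. By the coarea formula, some circle about $x$ of radius between $r$ and $2r$ meets $A$ in length at most $a/r\le C\sqrt a$. It cuts off a piece of area between $a/k$ and $a$.

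Apply this repeatedly, with $A$ the remainder of the union and $a$ the area still needed to make up one cell. The numbers $a$ decrease geometrically, so the cuts have bounded total length. ∎

**Lemma 4.3.** *Theorem 4 implies Theorem 2(a).*

*Proof.* Let $\mathcal H$ consist of the hexagonal cells all of whose neighbors are hexagonal cells. Bursting does not affect them, so they are regions of $\Gamma'$. Their perimeters, and hence the numbers $\delta_R$, are bounded by Lemma 4.2. Proposition 3.2 gives $E\le C\lambda$.

Choose an open set $U'$, with closure in $U$, on which the curvature is not identically zero. A point of $U'$ not covered by $\mathcal H$ lies in a cell that is not hexagonal, or in a hexagonal neighbor of such a cell. In both cases it is within a bounded distance of a defect, and that defect lies in $U$.

If $U$ contains $m$ defects, we may thus apply Theorem 4 to $U'$ with $D\le C(m+1)$. It gives $m\ge c\lambda$. ∎

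## 5. Proof of the curvature inequality

Suppose that the theorem fails. Then there is a sequence of examples with $\lambda\to\infty$ and $D(D+E)=o(\lambda^2)$. Set $M=M_0\sqrt{(D+E)/D}$, where $M_0$ is a constant large in terms of $\Lambda$. Then
$$M\le MD=o(\lambda),\qquad E\le M^2D,\qquad E/M=o(\lambda).\tag{5.1}$$
We will average the direction of the honeycomb over disks of radius $M$ and show that the result is nearly parallel.

Choose a small conformal coordinate disk in $U$, centered at a point of nonzero curvature. On $S_\lambda$ the metric is $e^{2\varphi}|dz|^2$ for $|z|<2\lambda$, where $\varphi(z)=\varphi_0(z/\lambda)$. The function $\varphi_0$ is smooth on the closed disk of radius 2, and its Laplacian is not zero at the origin. In this section, balls and integrals refer to the coordinate $z$.

### Developing the hexagons

Fix a tiling of the plane by regular hexagons of area 1. For each $R\in\mathcal H$ in the chart, choose an orientation-preserving similarity $q_R$ of ratio $e^{\varphi(z_R)}$, where $z_R\in R$, that takes the vertices of $R$ to within $C\epsilon_R$ of those of a tile. Here
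$$\epsilon_R=\delta_R+1/\lambda .$$

Let $\Omega$ be the set of points $z$ with $|z|<3\lambda/2$ such that $B(z,4M)$ is covered by closed hexagons of $\mathcal H$. Fix $z\in\Omega$.

An orientation-preserving matching of the vertices of one hexagon with those of a tile extends uniquely across each edge. It returns to itself around each vertex, because the vertex has degree 3. Since $B(z,4M)$ is simply connected, we obtain consistent matchings for all the hexagons that meet $B(z,3M)$.

On each such hexagon $R$, define $u$ to be $q_R$ followed by the symmetry of the tiling that realizes the matching. The map $u:B(z,3M)\to\mathbb C$ is discontinuous. It is determined up to an orientation-preserving symmetry of the tiling.

The similarities on two adjacent hexagons $R,R'$ agree up to $C(\epsilon_R+\epsilon_{R'})$ at the two ends of their common edge. Hence they differ by at most $C(\epsilon_R+\epsilon_{R'})$ on a bounded neighborhood of that edge. (When this number is small, the ends are a definite distance apart. Otherwise the bound is trivial.)

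A unit ball meets a bounded number of hexagons, and they are connected through their edges. On such a ball, $u$ therefore differs from a single similarity by at most $C\sum\epsilon_R$, where the sum is over these hexagons.

### Averaging

Let $\rho$ be a radial mollifier supported in the unit disk, and let $\rho_M$ be its dilate by $M$. Set $u_1=u*\rho$ and $v=u_1*\rho_M$. Define
$$\eta(z)^2=\frac1{M^2}\sum_{R\subset B(z,4M)}\delta_R^2+\frac{M^2}{\lambda^2}.$$
Then
$$\int_\Omega\eta^2\le C(E+M^2).\tag{5.2}$$
Since $\varphi$ varies by $O(M/\lambda)$ on $B(z,4M)$, the preceding estimate for $u$ gives
$$\int_{B(z,2M)}\operatorname{dist}^2\big(\nabla u_1,\;e^{\varphi(z)}SO(2)\big)\le CM^2\eta(z)^2 .$$

The rigidity theorem [FJM, Theorem 3.1] says that for a disk $B$ and a map $f\in W^{1,2}(B,\mathbb R^2)$ there is a rotation $Q$ with
$$\int_B|\nabla f-Q|^2\le C\int_B\operatorname{dist}^2(\nabla f,SO(2)).$$
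The constant does not depend on the disk. Applying it to $e^{-\varphi(z)}u_1$ and convolving with $\rho_M$, we get
$$\operatorname{dist}\big(\nabla v(z),e^{\varphi(z)}SO(2)\big)\le C\eta(z),\qquad|\nabla^2v(z)|\le C\eta(z)/M.\tag{5.3}$$

### The direction field

Fix a small constant $\eta_0$. At points of $\Omega$ where $\eta\le\eta_0$, write
$$\partial v=e^{\varphi+s+i\theta},\qquad\bar\partial v=\mu\,\partial v,$$
with $s$ and $\theta$ real. A symmetry of the tiling changes $\theta$ by a multiple of $\pi/3$. Thus $s$, $\mu$, $\nabla\theta$ and $w=e^{6i\theta}$ do not depend on the choice of $u$. By (5.3),
$$|s|+|\mu|\le C\eta,\qquad|\nabla\theta|\le C\eta/M.$$

The equality of mixed partial derivatives gives
$$\bar\partial(\varphi+s+i\theta)=\partial\mu+\mu\,\frac{\partial^2v}{\partial v}.$$
The last term is $O(\eta^2/M)$. Taking real and imaginary parts, we find
$$\nabla\theta-A=\operatorname{div}G+O(\eta^2/M),\qquad A=(-\varphi_y,\varphi_x),\tag{5.4}$$
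where the entries of the matrix $G$ are linear in $s$, $\operatorname{Re}\mu$ and $\operatorname{Im}\mu$. In particular, $|G|\le C\eta$.

Cover the disk $|z|<\lambda$ by a grid of squares of side $M$. Call a square bad if it contains a point outside $\Omega$ or a point where $\eta>\eta_0$. There are at most $C(D+E/M^2)\le CD$ bad squares.

Choose a smooth function $\psi$, with values in $[0,1]$ and $|\nabla\psi|\le C/M$, that vanishes near the bad squares and equals 1 at distance at least $M$ from them. Set $W=\psi w$. By (5.4),
$$\nabla W-6iAW=\operatorname{div}(6iWG)+f,\qquad|f|\le C\big(|\nabla\psi|+\psi\,\eta^2/M\big).$$
By (5.1) and (5.2),
$$\int|f|\le C(MD+E/M+M)=o(\lambda),\qquad\int|WG|^2=o(\lambda^2).$$
Also, $|W|=1$ outside a set of area at most $CM^2D=o(\lambda^2)$.

### Passing to the limit

Return to the variable $z/\lambda$ in the unit disk, and let $A_0=(-\partial_y\varphi_0,\partial_x\varphi_0)$. We have $|W|\le1$, and $|W|\to1$ in measure. Moreover, $\nabla W-6iA_0W$ is the divergence of a field that tends to zero in $L^2$, plus a term that tends to zero in $L^1$. In two dimensions both of these tend to zero in $W^{-1,3/2}$.

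Any weak limit $W_\infty$ satisfies $\nabla W_\infty=6iA_0W_\infty$. It is therefore smooth, with constant modulus. Taking the curl shows that it vanishes where the Laplacian of $\varphi_0$ does not. Hence $W_\infty=0$.

The embedding of $L^2$ in $W^{-1,3/2}$ is compact, so $W$ and $A_0W$ tend to zero in $W^{-1,3/2}$. Then so does $\nabla W$. The inequality of Nečas [N],
$$\|W\|_{L^{3/2}}\le C\big(\|\nabla W\|_{W^{-1,3/2}}+\|W\|_{W^{-1,3/2}}\big),$$
now contradicts $|W|\to1$. This proves Theorem 4. ∎

## 6. A honeycomb with a hierarchy of seams

This section proves Proposition 2.1. Let $H$ be a regular hexagon of area 1 centered at the origin, and let $\mathcal L$ be the lattice of its tiling.

**Proposition 6.1.** *There are a closed set $Z\subset S_\lambda$ covered by $C\lambda$ unit balls, an area-preserving local diffeomorphism $\Xi:S_\lambda\setminus Z\to\mathbb R^2/\mathcal L$, and a function $\eta:S_\lambda\to[1/\lambda,1/10]$ with the following properties. In normal coordinates at each point outside $Z$,*
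$$\operatorname{dist}(\nabla\Xi,SO(2))\le\eta,\qquad|\nabla^2\Xi|\le C\eta,\qquad|\nabla^3\Xi|\le C\eta^2 .$$
*Moreover,*
$$\int_{S_\lambda}\ \sup_{B(x,10)}\eta^2\,dx\le C\lambda .$$
*If $S$ is flat, both bounds $C\lambda$ can be replaced by $C\lambda^{1/2}\log\lambda$.*

**Lemma 6.2.** *Proposition 6.1 implies Proposition 2.1.*

*Proof.* Call a component of $\Xi^{-1}(\operatorname{int}H)$ a *tile* if it contains a point at distance at least 5 from $Z$. By path lifting, each tile is the image of $\operatorname{int}H$ under a branch $\Psi$ of $\Xi^{-1}$ defined near $H$. The tiles are disjoint, and each has area exactly 1.

Write the metric pulled back by $\Psi$ as $I+e$. Then
$$\det(I+e)=1,\qquad|e|\le C\bar\eta,\qquad|\nabla^2e|\le C\bar\eta^2,$$
where $\bar\eta$ is the supremum of $\eta$ on the tile. With $t$ the unit tangent, the perimeter of the tile is at most
$$2h+\tfrac12\int_{\partial H}e(t,t).$$
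Expand $e$ at the origin. The linear term contributes nothing, because $H$ is centrally symmetric. The constant term contributes $\frac h2\operatorname{tr}e(0)=-\frac h2\det e(0)$. So the perimeter is at most $2h+C\bar\eta^2$, and the perimeters of the tiles add up to at most $2hN+C\lambda$.

Up to a null set, the part of the surface not covered by tiles lies within distance 5 of $Z$. It has integer area and perimeter at most $C\lambda$, and it is covered by $C\lambda$ unit balls. Cut it along the boundaries of these balls. Fill the remaining cells with the pieces in order, making one more cut along a concentric circle each time a cell becomes full. The added length is at most $C\lambda$. The flat case is the same. ∎

### One seam

**Lemma 6.3.** *For each large constant $r_0$ there is $\theta_0>0$ with the following property. Let $\theta\le\theta_0$, $d=1/\theta$ and $\ell\ge20d$. Let $T$ be a smooth area-preserving map of $[0,\ell]\times[0,d]$ into the plane, with*
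$$|\nabla T-I|\le\theta,\qquad|\nabla^2T|\le\theta^2,\qquad|\nabla^3T|\le\theta^3 .$$
*Then there are an area-preserving local diffeomorphism $\tilde T$ on $[5d,\ell-5d]\times[0,d]$ and a set $Y$ of at most $2\theta\ell$ points on the line $y=0$ such that:*

1. *$\tilde T=T$ near the top side.*
2. *Near each point of the bottom side at distance at least $r_0$ from $Y$, the map $\tilde T$ is a translation by a vector of $\mathcal L$.*
3. *With $r=r_0+\operatorname{dist}(\cdot,Y)$, we have $|\nabla\tilde T-I|\le C/r$, $|\nabla^2\tilde T|\le C/r^2$ and $|\nabla^3\tilde T|\le C/r^3$.*

*The constant $C$ is absolute, and $\mathcal L$ may be rotated arbitrarily.*

*Proof.* Write $T(x,y)=(\xi,y')$. Since $T$ preserves area, the form $(y'-y)\,d\xi+(x-\xi)\,dy$ is closed. So $T$ has a generating function $F(\xi,y)$:
$$x=\xi+F_y,\qquad y'=y+F_\xi.\tag{6.1}$$
It satisfies $|\nabla^kF|\le Cd^{1-k}$ for $k=2,3,4$.

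Conversely, every function with small second derivatives defines an area-preserving map by (6.1). An affine function defines a translation. The translation lies in $\mathcal L$ when the gradient lies in $\mathcal L^\perp$, the lattice turned through a right angle. Every vector is within distance 1 of $\mathcal L^\perp$.

Take points $\xi_j$ at spacing $d$ along the bottom side. We choose affine functions $a_j$ in succession, with
$$a_0(\xi_0,0)=F(\xi_0,0),\qquad a_j(\xi_j,0)=a_{j-1}(\xi_j,0).$$
For $\nabla a_j$ we take a point of $\mathcal L^\perp$ within distance 1 of
$$\left(\frac{F(\xi_{j+1},0)-a_j(\xi_j,0)}d,\ F_y(\xi_j,0)\right).$$
This choice gives $|F-a_j|\le d$ at $(\xi_{j+1},0)$, so the errors do not accumulate. It follows that
$$|F-a_j|\le Cd,\qquad|\nabla(F-a_j)|\le C\qquad\text{for }|\xi-\xi_j|\le2d .$$
The affine function $a_j-a_{j-1}$ has bounded gradient and vanishes at $(\xi_j,0)$.

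Let $\omega$ be a smooth function equal to 0 on $(-\infty,-\frac14]$ and to 1 on $[\frac14,\infty)$. Assume that $d\ge r_0$, and set
$$P=a_0+\sum_{j\ge1}\omega\!\left(\frac{\xi-\xi_j}{y+r_0}\right)(a_j-a_{j-1}),\qquad
\tilde F=P+\omega\!\left(\frac yd-\frac12\right)(F-P).$$

The wedges $|\xi-\xi_j|<(y+r_0)/4$ are disjoint in the strip. Outside them, $P$ is one of the functions $a_j$. Inside them, $|\nabla^kP|\le C(y+r_0)^{1-k}$ for $k=2,3,4$. The same derivatives of $\tilde F-P$ are at most $Cd^{1-k}$.

When $r_0$ is large, $\tilde F$ therefore defines a map $\tilde T$ by (6.1). It has the stated properties, with $Y$ the set of points corresponding to the $(\xi_j,0)$. ∎

The strip satisfies
$$\iint r^{-2}\le C\ell\,\theta\log(1/\theta).\tag{6.2}$$

### The hierarchy

*Proof of Proposition 6.1.* Divide $S$ once and for all into finitely many smooth images of the unit square. Put their boundaries into $Z$. We treat each square separately.

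Subdivide the square dyadically $m$ times, where $2^m$ is comparable to $\lambda^{1/4}$. On $S_\lambda$ this produces $O(\lambda^{1/2})$ *grains*, of diameter comparable to $\lambda^{3/4}$. A common side of two grains is a *seam*. It has *level* $k$ if the smallest dyadic square containing both grains has side $2^{-k}$. The seams of level $k$ have total length at most $C2^k\lambda$.

Choose a positive orthonormal frame at the center of the square. Carry it by parallel transport from the center of each dyadic square to the centers of its four children, until it reaches the grains.

The frame of a grain determines normal coordinates $(s,t)$, with area element $j(s,t)\,ds\,dt$. Give the grain the area-preserving chart
$$\Phi(s,t)=\Big(\int_0^sj(s',t)\,ds',\ t\Big).$$
On the grain and its neighbors, $\nabla\Phi$ is within $C\lambda^{-1/2}$ of a rotation. Also $|\nabla^2\Phi|\le C/\lambda$ and $|\nabla^3\Phi|\le C/\lambda^2$.

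Let $\Phi,\Phi'$ be the charts on the two sides of a seam of level $k$. Their frames were carried from a common frame along paths of length $O(2^{-k})$ on $S$. The holonomy around a loop of that length is $O(4^{-k})$. Since $4^{-k}\ge c\lambda^{-1/2}$, the map $T=\Phi'\circ\Phi^{-1}$ satisfies the three bounds of Lemma 6.3 with
$$\theta_k=C_14^{-k},$$
for a large constant $C_1$.

Fix $r_0$ large. Put the seams with $\theta_k>\theta_0$ into $Z$. Their total length is at most $C\lambda$.

Replace each remaining seam by the curve with the same endpoints that is straight in the chart $\Phi$ of one of its grains. This changes its direction by $O(\lambda^{-1/4})$, so the angles of the grains stay bounded below. Rotate the plane so that the seam is horizontal, with the grain of $\Phi'$ above it.

Consider the strip of width $d=1/\theta_k\le C\lambda^{1/2}$ above the seam, shortened by $C_2d$ at both ends. If the constant $C_2$ is large, the shortened strips of different seams are disjoint. On each of them, set $\Xi=\tilde T\circ\Phi$ modulo $\mathcal L$. Elsewhere, let $\Xi$ be the chart of the grain modulo $\mathcal L$.

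By Lemma 6.3, the map $\Xi$ is smooth except on three sets, which we put into $Z$:

- the short sides of the strips;
- the two end pieces of each seam;
- the parts of the seams within $r_0$ of the sets $Y$.

The first two have length at most $C\lambda^{1/2}$ for each of the $O(\lambda^{1/2})$ seams. The sets $Y$ have at most $C\sum_k2^k\lambda\theta_k\le C\lambda$ points in all. So $Z$ is covered by $C\lambda$ unit balls.

Take $\eta=C/r$ on the strips and $\eta=C\lambda^{-1/2}$ elsewhere. For large $r_0$ we have $\eta\le1/10$. By (6.2),
$$\int\sup_{B(x,10)}\eta^2\,dx\le C\lambda+C\sum_k2^k\lambda\cdot4^{-k}(k+1)\le C\lambda .$$

If $S$ is flat, it is a torus. Divide it into nine parallelograms, with isometric charts whose transition maps are translations. Treat every seam as above with $\theta=\lambda^{-1/2}$, and take $\eta=1/\lambda$ off the strips. Both bounds become $C\lambda^{1/2}\log\lambda$. ∎

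This completes the proofs of Theorems 1 and 2.

## 7. The isoperimetric problem for polyhedra

We prove Theorem 3. By theorems of Lindelöf and Minkowski, a minimizing polyhedron exists, has exactly $N$ faces, and is circumscribed about a sphere (see [G], [Gr01]). Give the sphere area $N$, let $r$ be its radius, and let $\mathcal P$ be the set of points of contact.

The faces project radially to the Voronoi cells of $\mathcal P$. For any circumscribed polyhedron,
$$\frac{\text{area}^3}{\text{volume}^2}=36\pi\Big(1+\frac{6\pi J}{N^2}\Big),\qquad J=\int f(\operatorname{dist}(x,\mathcal P))\,dx,\tag{7.1}$$
where the integral is over the sphere and
$$f(t)=\tfrac23r^2\big(\sec^3(t/r)-1\big)=t^2+O(t^4/N)\qquad(0\le t\le r).$$
Let $\kappa=\int_H|y|^2\,dy=5/(18\sqrt3)$. The first assertion of the theorem says that $c\lambda\le J-\kappa N\le C\lambda$.

### Upper bound

For a tile in the proof of Lemma 6.2,
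$$\operatorname{dist}(\Psi(0),\Psi(y))^2\le|y|^2+\int_0^1e_{ty}(y,y)\,dt .$$
The expansion of $e$ used there shows that the integral of the left side over $H$ is at most $\kappa+C\bar\eta^2$.

Take for $\mathcal P$ the points $\Psi(0)$ and the centers of the balls covering $Z$. There are at most $N+C\lambda$ points, and $J\le\kappa N+C\lambda$. To obtain at most $N$ points, carry out this construction with $N-\lceil C'\sqrt N\rceil$ in place of $N$. By (7.1), this changes the bound on the quotient by $O(N^{-3/2})$.

### Size of the faces

The following argument is standard; compare [Gr04]. Let $\rho$ be the largest distance from a point of the sphere to the optimal set $\mathcal P$. Then $c\rho^4\le J\le CN$, so $\rho=o(r)$.

Deleting a point of $\mathcal P$ whose nearest neighbor is at distance $s\le2\rho$ raises $J$ by at most $C\rho^3s$. Inserting it again at a farthest point lowers $J$ by at least $c\rho^4$. By minimality, $s\ge c\rho$.

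Comparing areas, we find $c\le\rho\le C$. Thus the Voronoi cells have bounded diameter, a bounded number of sides, and area bounded below.

### Lower bound

We use a quantitative version of Fejes Tóth's moment argument. Cut each face into triangles with a common vertex at its point of contact. Suppose that a triangle has area $A$, angle $t$ at that vertex, and adjacent sides $p,q$. Its second moment about the vertex is
$$\frac A6(p-q)^2+\frac{A^2}{\phi(t)},\qquad\phi(t)=\frac{3\sin t}{2+\cos t}.$$
The moments add up to $J+O(1)$, the areas to $N+O(1)$, and the angles to $2\pi N$. The number of triangles is $6N-12-2\nu$, where $\nu$ is the sum of $\deg-3$ over the vertices of the polyhedron.

We have
$$\phi''(t)=-\frac{6\sin t\,(1-\cos t)}{(2+\cos t)^3}.$$
So the tangent line $\ell$ to $\phi$ at $\pi/3$ satisfies $\ell(t)-\phi(t)\ge c(t-\pi/3)^2$ on $[0,\pi]$, and in particular $\ell(0)>0$. Since $6\kappa\phi(\pi/3)=1$, completing the square gives
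$$J-\kappa N=O(1)+2\kappa^2\ell(0)\,\nu+\sum\left[\frac A6(p-q)^2+\frac{(A-\kappa\phi(t))^2}{\phi(t)}+\kappa^2\big(\ell(t)-\phi(t)\big)\right].$$

Every bracket is nonnegative. A face that is not a hexagon has an angle with $|t-\pi/3|\ge\pi/21$, and so contributes at least $c$.

A hexagon contributes at least $c\delta^2$. Indeed, if its contribution $\beta$ is small, then $t-\pi/3$, $A-1/6$ and $p-q$ are $O(\sqrt\beta)$ for all six triangles. Otherwise we use that $\delta$ is bounded. Passing from the faces to the Voronoi cells changes $\sum\delta^2$ by $O(1)$.

Let $b$ be the number of faces that are not hexagons. We have shown that
$$b+\sum\delta^2\le C(J-\kappa N+C)\le C\lambda.\tag{7.2}$$

Euler's formula gives $12+2\nu\le3b$. Apply Theorem 4 to the hexagonal Voronoi cells whose vertices all have degree 3. We may take $D\le Cb$ and $E\le C\lambda$, so $b\ge c\lambda$. By (7.2), $J-\kappa N\ge c\lambda$ as well. This proves Theorem 3. ∎

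## Appendix. A proof of Lemma 3.1

By (3.1), $\Delta\ge0.47L+\gamma n-5$. We may therefore assume that $n$ and $L$ are bounded.

Write $\alpha=\min(1,a)$ and $\sum\tau(x_e)=T_+-T_-$, separating the positive and negative terms. We claim that
$$L-hT_-\ge2\sqrt{\pi\alpha}.$$
If $T_-\ge2.2$, this follows from $L\ge2\sqrt\pi\,T_-$. If $T_-\le2.2$, reflect the edges with $x_e<0$ in their chords. The isoperimetric inequality gives
$$L\ge2\sqrt{\pi(\alpha+2T_-)}\ge2\sqrt{\pi\alpha}+2T_-,$$
and $h<2$. The claim follows. Hence
$$\Delta\ge2\sqrt{\pi\alpha}-2h\alpha+hT_++\gamma(n-6).$$

The concave function $2\sqrt{\pi\alpha}-2h\alpha$ is nonnegative on $[0,\frac12]$. It exceeds $0.31>6\gamma$ on $[\frac1{100},\frac12]$, and it exceeds $-0.18$ on $[\frac12,1]$. This gives $\Delta\ge c$ when $a\le1/2$. It also gives $\Delta\ge c$ when $n\le2$ and $a\ge1/2$, because then $\sum x_e=a$ and $T_+\ge1/2$.

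Now let $n\ge3$ and $a\ge1/2$, so that Hales's inequality applies. Replacing each edge by a circular arc with the same chord and the same $x_e$ lowers $\Delta$ by the length saved. The resulting curves lie in a compact finite-dimensional family, on which $\Delta$ vanishes only at the regular hexagon. Thus $\Delta\ge c$, unless $n=6$ and both $\delta$ and $\sigma$ are as small as we please.

In that case, put $x=\sum x_e$. An edge with chord length $l$ exceeds its chord by at least $(6+o(1))x_e^2/l^3$. Here $l^3$ is close to $0.239$, so
$$\sigma\ge24\sum x_e^2\ge4x^2 .$$

The chords form a convex hexagon of area $a-x$. By [IN], the isoperimetric deficit of a convex hexagon is at least a constant times the variance of its side lengths plus the variance of the distances of its vertices from their centroid. So its perimeter is at least $2h\sqrt{a-x}+c\delta_0^2$, where $\delta_0$ is the distance of its vertices from those of a regular hexagon of the same area.

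For $(a,x)$ near $(1,0)$, Taylor's formula gives
$$2h\sqrt{a-x}+hx-2h\alpha\ge|a-1|-x^2 .$$
Combining these estimates,
$$\Delta\ge\tfrac12\sigma+x^2+|a-1|+c\delta_0^2 .$$
Since $\delta\le\delta_0+C(|a-1|+|x|)$, the lemma follows. ∎

## References

[B+] A. R. Bausch et al., Grain boundary scars and spherical crystallography, Science 299 (2003), 1716–1718.

[BNT] M. J. Bowick, D. R. Nelson, A. Travesset, Interacting topological defects on frozen topographies, Phys. Rev. B 62 (2000), 8738–8751.

[CDM] M. Caroccia, K. DeMason, F. Maggi, On the emergence of almost-honeycomb structures in low-energy planar clusters, arXiv:2501.05373.

[CF] S. J. Cox, E. Flikkema, The minimal perimeter for $N$ confined deformable bubbles of equal area, Electron. J. Combin. 17 (2010), R45.

[CM] M. Caroccia, F. Maggi, A sharp quantitative version of Hales' isoperimetric honeycomb theorem, J. Math. Pures Appl. 106 (2016), 935–956.

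[FJM] G. Friesecke, R. D. James, S. Müller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, Comm. Pure Appl. Math. 55 (2002), 1461–1506.

[FT] L. Fejes Tóth, The isepiphan problem for $n$-hedra, Amer. J. Math. 70 (1948), 174–180.

[G] M. Goldberg, The isoperimetric problem for polyhedra, Tôhoku Math. J. 40 (1935), 226–236.

[Gr01] P. M. Gruber, Optimal configurations of finite sets in Riemannian 2-manifolds, Geom. Dedicata 84 (2001), 271–320.

[Gr04] P. M. Gruber, Optimum quantization and its applications, Adv. Math. 186 (2004), 456–497.

[H01] T. C. Hales, The honeycomb conjecture, Discrete Comput. Geom. 25 (2001), 1–22.

[H02] T. C. Hales, The honeycomb problem on the sphere, arXiv:math/0211234.

[IN] E. Indrei, L. Nurbekyan, On the stability of the polygonal isoperimetric inequality, Adv. Math. 276 (2015), 62–86.

[LL] G. Lauteri, S. Luckhaus, An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity, arXiv:1608.06155.

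[M] F. Morgan, Soap bubbles in $\mathbb R^2$ and in surfaces, Pacific J. Math. 165 (1994), 347–361.

[MEMP] Q. Maurmann, M. Engelstein, A. Marcuccio, T. Pritchard, Asymptotics of perimeter-minimizing partitions, Canad. Math. Bull. 53 (2010), 516–525.

[N] J. Nečas, Sur les normes équivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercivité des formes formellement positives, in Équations aux dérivées partielles, Presses de l'Université de Montréal, 1966.

[PDM] A. Pérez-Garrido, M. J. W. Dodgson, M. A. Moore, Influence of dislocations in Thomson's problem, Phys. Rev. B 56 (1997), 3640–3643.

[RS] W. T. Read, W. Shockley, Dislocation models of crystal grain boundaries, Phys. Rev. 78 (1950), 275–289.

[Th] D'Arcy Thompson, On Growth and Form, Cambridge, 1952.
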